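\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lk}{\operatorname{lk}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{When the two higher Stasheff--Tamari orders coincide}
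\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 06A07, 52B11; Secondary: 05E10}
\keywords{Cyclic polytopes, higher Bruhat orders, higher Stasheff--Tamari orders, triangulations}

\begin{document}

\begin{abstract}
We prove that the two higher Stasheff--Tamari orders on triangulations of the cyclic polytope $C(m,\delta)$ coincide if and only if $\delta\leq 4$ or $m\leq\delta+5$. In particular, the 1996 conjecture of Edelman and Reiner is false, contrary to a published proof. The smallest counterexample lies in $C(11,5)$ and can be checked by hand. We also show that either order is a lattice if and only if $\delta\leq 3$ or $m\leq\delta+4$. These results decide the corresponding questions for tilting modules and maximal green sequences of the higher Auslander algebras of type $A$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper has two aims. The main one is to find all cyclic polytopes for which the two higher Stasheff--Tamari orders agree. The other is to find all those for which the orders are lattices.

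The triangulations of the cyclic polytope $C(m,\delta)$ carry two partial orders, both of which give the Tamari lattice when $\delta=2$. The first order $\leq_1$, which goes back to Kapranov and Voevodsky \cite{KV}, is generated by increasing bistellar flips. The second order $\leq_2$ compares the heights of triangulations after lifting them to $C(m,\delta+1)$. The first order is contained in the second. Edelman and Reiner conjectured that they are equal, and proved this for $\delta\leq 3$ \cite{ER}. See \cite{RR} for a survey.

Williams \cite{W20} described both orders by means of $\lfloor\delta/2\rfloor$-simplices, and interpreted them in the representation theory of the higher Auslander algebras of type $A$, building on \cite{OT}. He also confirmed the conjecture by computer for $m=\delta+4$ with $\delta\leq16$, for $m=\delta+5$ with $\delta\leq 6$, and for $C(10,4)$. He subsequently published a proof of the whole conjecture \cite{W26}. We show that the conjecture nevertheless fails, just beyond the computed range.

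\begin{introthm}[Theorem \ref{thm-counter}]\label{thmA}
There are triangulations $\cT<_2\cT'$ of $C(11,5)$ such that no increasing flip of $\cT$ lies weakly below $\cT'$ in the second order. Hence $\cT\not\leq_1\cT'$.
\end{introthm}

This contradicts the main theorem of \cite{W26}. We therefore list both triangulations in full, so that the claim can be checked directly, and we use no result of that paper. Remark \ref{rmk-gap} shows how its strategy breaks down on this example.

Our main theorem determines how much of the conjecture is true.

\begin{introthm}[Corollary \ref{cor-fail}, Theorem \ref{thm-four} and Theorem \ref{thm-few}]\label{thmB}
The two higher Stasheff--Tamari orders on triangulations of $C(m,\delta)$ coincide if and only if $\delta\leq4$ or $m\leq\delta+5$.
\end{introthm}

So the example of Theorem \ref{thmA} is minimal both in dimension and in number of vertices. There is a parallel with the higher Bruhat orders $\cB(m,k)$ of Manin and Schechtman \cite{MS}. These agree with inclusion when $k\leq2$ or $m-k\leq4$, but not for $\cB(8,3)$, by work of Ziegler \cite{Zie} and of Felsner and Weil \cite{FW}. We deduce the case $m\leq\delta+5$ from Ziegler's theorem. The case $\delta=4$ needs a separate argument. It is an extension problem for certain simplicial complexes on the moment curve in dimension five, one dimension beyond the general extension theorem of Lee and Nevo \cite{LN}.

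The same tools settle the lattice property. It holds for $\delta\leq3$ by \cite{ER}. It fails for the second order on $C(9,4)$ by a computation reported in \cite{ERR}, and further cases were computed in \cite{W20}.

\begin{introthm}[Theorem \ref{thm-lattice}]\label{thmC}
Each higher Stasheff--Tamari order on triangulations of $C(m,\delta)$ is a lattice if and only if $\delta\leq3$ or $m\leq\delta+4$.
\end{introthm}

Through the dictionary of \cite{W20}, these theorems say exactly when the two orders on tilting modules, and the two orders on maximal green sequences, agree for the higher Auslander algebras of type $A$ (Corollary \ref{cor-alg}).

Section \ref{sec-back} collects the background. Section \ref{sec-five} gives the counterexample and extends it to all $\delta\geq5$ and $m\geq\delta+6$. Section \ref{sec-four} treats dimension four. Section \ref{sec-few} treats polytopes with few vertices and the lattice property, and Section \ref{sec-alg} states the algebraic consequences.

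\section{Background}\label{sec-back}

We write $[m]=\{1,\dots,m\}$. A \emph{tuple} is a subset $Z=(z_0,\dots,z_k)$ listed in increasing order. For a set $X$ of tuples, let $X*v=\{A\cup v\mid A\in X\}$. Throughout, $\delta\geq1$ and $m\geq\delta+1$.

\subsection{Cyclic polytopes and the two orders}

The polytope $C(m,\delta)$ is the convex hull of the points $(t,t^2,\dots,t^\delta)$ for $t\in[m]$, and $C(Z,\delta)$ is defined likewise for a tuple $Z$. We identify simplices with their vertex tuples. A triangulation is identified with its set of $\delta$-simplices, and its \emph{faces} are the subsets of these. The set of triangulations is $\cS(m,\delta)$. It does not depend on which points of the moment curve are used. The words ``above'' and ``below'' refer to the last coordinate.

For $Z=(z_0,\dots,z_k)$, put
\[Z^+=\{z_k,z_{k-2},\dots\},\qquad Z^-=\{z_{k-1},z_{k-3},\dots\}.\]
By Gale's Evenness Criterion, the lower facets of the simplex $Z$ in $\mathbb{R}^k$ are the $Z\setminus z$ with $z\in Z^+$, and its upper facets are the $Z\setminus z$ with $z\in Z^-$. The circuits of $C(m,\delta)$ are the pairs $(Z^-,Z^+)$ with $\#Z=\delta+2$. The two halves of a circuit cross at one point of $\mathbb{R}^\delta$, and over this point $Z^+$ is strictly above $Z^-$ in $\mathbb{R}^{\delta+1}$.

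Suppose that $\#Z=\delta+2$ and that $\cT\in\cS(m,\delta)$ contains all lower facets of $Z$. Replacing them by the upper facets is the \emph{increasing flip} at $Z$. It removes the faces containing $Z^-$ and creates the faces containing $Z^+$. Increasing flips generate the order $\leq_1$.

Lifting the simplices of $\cT$ to $C(m,\delta+1)$ gives the graph of a function $h_\cT$ on $C(m,\delta)$. By definition, $\cT\leq_2\cT'$ if $h_\cT\leq h_{\cT'}$. The two posets are denoted $\cS_1(m,\delta)$ and $\cS_2(m,\delta)$. The following is a form of \cite[Theorems A(2) and B(2)]{W20} which covers both parities.

\begin{lemma}\label{lem-second}
We have $\cT\leq_2\cT'$ if and only if there is no $(\delta+2)$-tuple $Z$ such that $Z^+$ is a face of $\cT$ and $Z^-$ is a face of $\cT'$.
\end{lemma}
\begin{proof}
If $Z$ exists, then $h_\cT>h_{\cT'}$ where its halves cross. Conversely, let $h_\cT(x)>h_{\cT'}(x)$. Subtracting the barycentric coordinates of $x$ in $\cT'$ from those in $\cT$ gives an affine dependence which takes a positive value on $t^{\delta+1}$. Write it as a sum of circuits which conform to it in sign. One of them is positive on $t^{\delta+1}$, and its support is the required $Z$.
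\end{proof}

\subsection{Sections}

A triangulation $\cT\in\cS(m,\delta)$ is a \emph{section} of $\cP\in\cS(m,\delta+1)$ if its simplices are faces of $\cP$. For simplices of $\cP$, write $S\dashrightarrow S'$ if an upper facet of $S$ is a lower facet of $S'$. Let $\preceq$ be the reflexive and transitive closure of this relation.

\begin{theorem}[{Rambau \cite[Theorem 1.1 and Section 5]{Ram}}]\label{thm-rambau}
\leavevmode
\begin{enumerate}
\item The poset $\cS_1(m,\delta)$ has a minimum and a maximum. They are the \emph{lower} and \emph{upper triangulations}, formed by the lower and upper facets of $C(m,\delta+1)$. The tuples flipped along a maximal chain form a triangulation of $C(m,\delta+1)$, which has every member of the chain as a section.
\item The relation $\preceq$ is a partial order on $\cP$. Taking the simplices below a section gives a bijection between sections of $\cP$ and order ideals of $\cP$. Adding one simplex to an ideal corresponds to an increasing flip.
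\end{enumerate}
\end{theorem}

Consequently, as in \cite[Section 4]{ERR},
\begin{equation}\label{eq-common}
\cT\leq_1\cT'\iff \cT\leq_2\cT'\text{ and $\cT,\cT'$ are sections of a common }\cP\in\cS(m,\delta+1).
\end{equation}

\subsection{Operations on triangulations}

Let $\pi$ be a weakly increasing surjection from $[m]$ onto a tuple $V$ with $\#V\geq\delta+1$. The \emph{contraction} $\pi\cT$ consists of the $\pi(S)$ with $S\in\cT$ and $\pi$ injective on $S$. It triangulates $C(V,\delta)$. To see this, slide the points in each fibre of $\pi$ together along the moment curve. The simplices which do not degenerate cover the limit, and a circuit among their faces would lift to one in $\cT$.

The \emph{link} $\lk_m\cT=\{S\setminus m\mid m\in S\in\cT\}$ of the last vertex is a triangulation of $C(m-1,\delta-1)$ \cite{Ram}.

\begin{lemma}\label{lem-ops}
Contraction preserves both orders, and $\lk_m$ reverses both orders.
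\end{lemma}
\begin{proof}
A flip at $Z$ induces the flip of $\pi\cT$ at $\pi(Z)$ if $\pi$ is injective on $Z$, and otherwise leaves $\pi\cT$ unchanged. It induces a decreasing flip of the link if $m\in Z$, and otherwise leaves the link unchanged. For the second order, use Lemma \ref{lem-second}. Faces of $\pi\cT$ lift injectively to faces of $\cT$, and for $Y\subseteq[m-1]$ we have $(Y\cup m)^+=Y^-\cup m$ and $(Y\cup m)^-=Y^+$.
\end{proof}

\begin{lemma}[{Rambau--Santos \cite[Lemma 4.7]{RS}}]\label{lem-expand}
Let $\delta\geq3$, $m\geq\delta+2$ and $v=m-1$. Let $\cQ\in\cS(v,\delta)$, let $\cW$ be a section of $\cL=\lk_v\cQ$, and let $J\subseteq\cL$ be the ideal below $\cW$. Then
\[\cQ[\cW]=\{S\in\cQ\mid v\notin S\}\ \cup\ (\cL\setminus J)*v\ \cup\ J*m\ \cup\ \cW*v*m\]
is a triangulation of $C(m,\delta)$. Every $\cT\in\cS(m,\delta)$ has this form, where $\cQ$ is obtained by contracting $m$ to $v$, and $\cW=\lk_v\lk_m\cT$.
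\end{lemma}

\section{The higher Stasheff--Tamari orders in dimension five and above}\label{sec-five}

\subsection{A counterexample}

Write $\mathtt a=10$ and $\mathtt b=11$, and omit brackets and commas. Let $\cT$ consist of the following $42$ tuples.
\[\begin{array}{ll}
\text{(i)}&\mathtt{123456\ \ 145678\ \ 134678\ \ 145689\ \ 134689}\\[2pt]
\text{(ii)}&\mathtt{136789\ \ 123789\ \ 123679\ \ 123469\ \ 124569\ \ 234569}\\[2pt]
\text{(iii)}&\mathtt{12349a\ \ 12459a\ \ 12569a\ \ 23459a\ \ 23569a}\\
&\mathtt{12679a\ \ 23679a\ \ 12789a\ \ 23789a\ \ 36789a}\\[2pt]
\text{(iv)}&\mathtt{1234ab\ \ 1245ab\ \ 1256ab\ \ 1267ab\ \ 1278ab\ \ 1289ab\ \ 2345ab\ \ 2356ab}\\
&\mathtt{2367ab\ \ 2378ab\ \ 2389ab\ \ 3678ab\ \ 3689ab\ \ 6789ab\ \ 3569ab\ \ 3459ab}\\[2pt]
\text{(v)}&\mathtt{34569b\ \ 34689b\ \ 45689b\ \ 34678b\ \ 45678b}
\end{array}\]
Let $\cT'$ consist of the following $27$ tuples. It has no group (ii).
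\[\begin{array}{ll}
\text{(i)}&\mathtt{123456\ \ 145678\ \ 134678\ \ 145689\ \ 134689}\\[2pt]
\text{(iii)}&\mathtt{16789a}\\[2pt]
\text{(iv)}&\mathtt{1678ab\ \ 1689ab\ \ 6789ab\ \ 1569ab\ \ 1459ab\ \ 1349ab\ \ 1239ab}\\[2pt]
\text{(v)}&\mathtt{14569b\ \ 13469b\ \ 13689b\ \ 12389b\ \ 13678b\ \ 12378b\ \ 12367b}\\
&\mathtt{12346b\ \ 12456b\ \ 23456b\ \ 34689b\ \ 45689b\ \ 34678b\ \ 45678b}
\end{array}\]

\begin{lemma}
Both $\cT$ and $\cT'$ are triangulations of $C(11,5)$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm-rambau}(1), it suffices to check that each list, in the order written, is a sequence of increasing flips from the lower triangulation of $C(11,4)$ to the upper one. The former consists of the $28$ tuples $(1,i,i+1,j,j+1)$, and the latter of the $28$ tuples $(i,i+1,j,j+1,11)$. The flip at $S$ replaces $S\setminus s_1$, $S\setminus s_3$, $S\setminus s_5$ by $S\setminus s_0$, $S\setminus s_2$, $S\setminus s_4$.

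We record the intermediate stages of this check. After group (i), the $4$-simplices inside $[9]$ are
\[\begin{array}{l}
\mathtt{12346\ \ 12367\ \ 12378\ \ 12389\ \ 12456\ \ 13469\ \ 13678\ \ 13689}\\
\mathtt{14569\ \ 16789\ \ 23456\ \ 34678\ \ 34689\ \ 45678\ \ 45689}.
\end{array}\]
After group (ii) of $\cT$, they are
\[\begin{array}{l}
\mathtt{12349\ \ 12459\ \ 12569\ \ 12679\ \ 12789\ \ 23459\ \ 23569\ \ 23679}\\
\mathtt{23789\ \ 34569\ \ 34678\ \ 34689\ \ 36789\ \ 45678\ \ 45689}.
\end{array}\]
In both lists, after group (iii), the $4$-simplices containing $\mathtt a$ but not $\mathtt b$ are the tuples of group (iv) with $\mathtt b$ deleted. After group (iv), those containing $\mathtt a$ are the $(i,i+1,9,10,11)$, and those inside $[9]$ are the tuples of group (v) with $\mathtt b$ deleted. Group (v) then leads to the upper triangulation.
\end{proof}

\begin{theorem}\label{thm-counter}
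We have $\cT<_2\cT'$, but no increasing flip $\cT_1$ of $\cT$ satisfies $\cT_1\leq_2\cT'$. Hence $\cT\not\leq_1\cT'$.
\end{theorem}
\begin{proof}
For a $7$-tuple $Z$, the triangle $Z^-=(z_1,z_3,z_5)$ is internal, meaning that it lies in no facet of $C(11,5)$. An internal triangle of a triangulation equals $S^+=(s_1,s_3,s_5)$, where $S$ is the simplex containing the points just beneath it \cite[Lemmas 4.2 and 4.3]{W20}. Thus the internal triangles are the $S^+$ with $s_5\neq11$. Those of $\cT'$ are
\[\mathtt{246},\quad\mathtt{468},\quad\mathtt{368},\quad\mathtt{469},\quad\mathtt{369},\quad\mathtt{68a}.\]
Those of $\cT$ are these six and fifteen others. We list the fifteen together with the number of simplices of $\cT$ containing each.
\begin{equation}\label{eq-table}
\begin{array}{c|l}
6\text{ simplices}&\mathtt{249\ \ 259\ \ 279\ \ 359\ \ 379\ \ 24a\ \ 28a\ \ 35a\ \ 37a\ \ 38a}\\
8\text{ simplices}&\mathtt{269\ \ 25a\ \ 26a\ \ 27a\ \ 36a}
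\end{array}
\end{equation}

If $Z^-$ is a face of $\cT'$, then it is a face of $\cT$, and so $Z^+$ is not a face of $\cT$. By Lemma \ref{lem-second}, $\cT<_2\cT'$.

Now let $\cT_1$ be the increasing flip of $\cT$ at some $Z$. Then $Z^-$ lies in exactly four simplices of $\cT$, the lower facets of $Z$. So $Z^-$ does not appear in \eqref{eq-table}, and is therefore a face of $\cT'$. Since $Z^+$ is a face of $\cT_1$, Lemma \ref{lem-second} gives $\cT_1\not\leq_2\cT'$. Finally, the first step of a sequence of increasing flips from $\cT$ to $\cT'$ would be weakly below $\cT'$ in the second order.
\end{proof}

\begin{remark}
The example can be checked in a second way using \cite[Theorems B and C]{W20}. Both sets of internal triangles are supporting and bridging in the sense of that paper. Deleting $\mathtt{359}$ or $\mathtt{379}$ from the larger set leaves $\mathtt{35a}$ or $\mathtt{279}$, respectively, without support. Deleting any other triangle of \eqref{eq-table} destroys the bridging property.
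\end{remark}

\begin{remark}\label{rmk-gap}
As its introduction explains, \cite{W26} finds a flip by contracting the triangulation, choosing a flip of the contraction, and recovering a flip when the contraction is undone. We do not locate the error at a particular line, but this recovery is not always possible. Contract $\mathtt b$ to $\mathtt a$ in our example. The triangle $\mathtt{359}$ then lies in only four simplices, so the contraction of $\cT$ has an increasing flip at $\mathtt{234569a}$, which stays below the contraction of $\cT'$. Yet $\cT$ has no increasing flip at any $Z\subset\mathtt{234569ab}$. Indeed, $Z^-$ would be one of $\mathtt{359}$, $\mathtt{35a}$, $\mathtt{36a}$, which appear in \eqref{eq-table}, or one of $\mathtt{369}$, $\mathtt{469}$, which lie in the simplex $\mathtt{134689}$.
\end{remark}

\subsection{Larger polytopes}

In this subsection $\cT$ and $\cT'$ are arbitrary again. We use two constructions from \cite[Section 3]{ERR} and \cite[Theorem 4.2]{Ram}. For $\cT\in\cS(m,\delta)$, the sets
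\begin{align*}
\iota\cT&=\cT\cup\{F\cup(m+1)\mid F\text{ an upper facet of }C(m,\delta)\},\\
\widehat\cT&=\cT*(m+1)\cup\{(s_0,\dots,s_{\delta-1},l,l+1)\mid S\in\cT,\ s_{\delta-1}<l<s_\delta\}
\end{align*}
are triangulations of $C(m+1,\delta)$ and of $C(m+1,\delta+1)$ respectively.

\begin{proposition}\label{prop-up}
\leavevmode
\begin{enumerate}
\item The map $\iota$ preserves both orders, and contracting $m+1$ to $m$ is a left inverse of it.
\item The map $\cT\mapsto\widehat\cT$ reverses the second order, and $\lk_{m+1}$ is a left inverse of it.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), the added simplices do not depend on $\cT$, and they all contain $m$ and $m+1$.

In (2), the statement about the link is clear. Let $\cT\leq_2\cT'$, and suppose that a $(\delta+3)$-tuple $Z$ has $Z^+$ a face of $\widehat{\cT'}$ and $Z^-$ a face of $\widehat\cT$. Let $z<z'$ be the two largest elements of $Z$. The elements of $Z^+\setminus z'$ are at most $z'-2$, so inspection of the two kinds of simplex shows that $Z^+\setminus z'$ is a face of $\cT'$. Similarly, $(Z^-\setminus z)\cup s$ is a face of $\cT$ for some $s\geq z$: take $s=z$ for the first kind of simplex and $s=s_\delta$ for the second. Then $Y=(Z\setminus\{z,z'\})\cup s$ has $Y^+$ in $\cT$ and $Y^-$ in $\cT'$. This contradicts Lemma \ref{lem-second}. Hence $\widehat{\cT'}\leq_2\widehat\cT$.
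\end{proof}

\begin{corollary}\label{cor-fail}
If $\delta\geq5$ and $m\geq\delta+6$, then $\cS_1(m,\delta)\neq\cS_2(m,\delta)$.
\end{corollary}
\begin{proof}
Suppose that $\cT\leq_2\cT'$ and $\cT\not\leq_1\cT'$. By Proposition \ref{prop-up} and Lemma \ref{lem-ops}, the same holds for the pairs $(\iota\cT,\iota\cT')$ and $(\widehat{\cT'},\widehat\cT)$. Now start from Theorem \ref{thm-counter}.
\end{proof}

\section{The higher Stasheff--Tamari orders in dimension four}\label{sec-four}

We argue by induction on $m$, contracting the last vertex. Instead of lifting a single flip, we lift a whole five-dimensional triangulation as in \eqref{eq-common}. We first isolate the obstruction to such a lift, and then show that it can be avoided.

\subsection{Frames and obstructions}

\begin{definition}
A \emph{frame} consists of a triangulation $\cM\in\cS(n,4)$, sections $\cL'\leq_2\cL$ of $\cM$, a section $\cW$ of $\cL$, and a section $\cW'$ of $\cL'$, such that $\cW\leq_2\cW'$. Its \emph{region} $R$ is the set of simplices of $\cM$ which are below $\cL$ and not below $\cL'$. We write $J\subseteq\cL$ and $J'\subseteq\cL'$ for the ideals below $\cW$ and $\cW'$.

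An \emph{obstruction} is a pair $S\preceq S'$ in $R$ such that $S$ has a lower facet in $\cL'\setminus J'$ and $S'$ has an upper facet in $J$. The frame is \emph{flip-free} if no $6$-tuple has all its lower facets in $R$.
\end{definition}

Thus $\cL,\cL'$ consist of tetrahedra and $\cW,\cW'$ triangulate a polygon. A simplex $S=(p,a,q,y,r)$ has $S^+=(p,q,r)$ and $S^-=(a,y)$. We call $(p,q,y,r)$ its \emph{first} upper facet and $(p,a,q,r)$ its \emph{second}. The triangle $S^+$ is an upper facet of the first and a lower facet of the second.

The following facts hold because $R$ fills the space between the two sections.
\begin{enumerate}
\item[(F1)] If $S\in R$, then $S^-$ is not a face of $\cL$ and $S^+$ is not a face of $\cL'$.
\item[(F2)] Let $(p,q)$ be an edge of $\cL$ or of a simplex of $R$. Then $\cL'$, and hence $\cW'$, has no triangle $(x,y,z)$ with $x<p<y<q<z$.
\item[(F3)] An upper facet of a simplex of $R$ either lies in $\cL$ or is a lower facet of a simplex of $R$. A tetrahedron of $\cL\setminus\cL'$ is an upper facet of a simplex of $R$.
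\end{enumerate}
A simplex of $R$ is maximal in $R$ exactly when both of its upper facets lie in $\cL$.

Call a $6$-tuple $Y$ a \emph{wedge} if $Y\setminus y_1$ and $Y\setminus y_5$ belong to $R$. Its \emph{width} is $y_4-y_2$. The next lemma describes what happens when we move upwards around a triangle.

\begin{lemma}\label{lem-climb}
Let $S=(p,a,q,y,r)\in R$ and $A=(p,q,r)$. There are vertices $a=c_1<\dots<c_l$, each satisfying $p<c_i<q$ or $c_i>r$, such that $A\cup\{c_i,c_{i+1}\}\in R$ for all $i<l$, and such that either
\begin{enumerate}
\item $A\cup c_l\in\cL$, or
\item $A\cup c_l$ is a facet of some $\widetilde S\in R$ with $\widetilde S^-\subset A$.
\end{enumerate}
If $c_{i-1}<q$ and $c_{i+1}>r$, then $A\cup\{c_{i-1},c_i,c_{i+1}\}$ is a wedge of width greater than $r-q$.
\end{lemma}
\begin{proof}
The tetrahedron $A\cup c_1$ is an upper facet of $S$. Suppose that $A\cup c_i$ is an upper facet of a simplex of $R$. If it lies in $\cL$, we stop. Otherwise, by (F3), it is a lower facet of some $\widetilde S=A\cup\{c_i,w\}\in R$. So an even number of elements of $A\cup c_i$ exceed $w$.

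If $c_i<q$, this means that $w<p$, $c_i<w<q$ or $w>r$. If $c_i>r$, it means that $w<p$, $q<w<r$ or $w>c_i$. When $w<p$ or $q<w<r$, the edge $\widetilde S^-$ is one of $(p,q)$, $(p,r)$, $(q,r)$, and we stop. In the remaining cases $A\cup w$ is an upper facet of $\widetilde S$, and we continue with $c_{i+1}=w$.

For the last claim, $Y=A\cup\{c_{i-1},c_i,c_{i+1}\}$ has $y_1=c_{i-1}$ and $y_5=c_{i+1}$, so it is a wedge. Its width is $r-c_i$ if $c_i<q$, and $c_i-q$ if $c_i>r$.
\end{proof}

\begin{lemma}\label{lem-wedge}
A flip-free frame has no wedges.
\end{lemma}
\begin{proof}
Suppose that $Y=(p,a,q,y,r,z)$ is a wedge of maximal width. Apply Lemma \ref{lem-climb} to $S=Y\setminus z$. The simplex $S_1=Y\setminus a\in R$ has $S_1^-=(q,r)\subset A$. By (F1), $A$ is not a face of $\cL$, so we are in case (2).

Every facet of $\widetilde S$ containing $A$ contains $\widetilde S^-$, and so is a lower facet. Hence the points just above a relative interior point of $A$ lie in the interior of $\widetilde S$. The same is true of $S_1$. Therefore $\widetilde S=S_1$, which forces $c_l=z$.

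If $l=2$, then $Y\setminus y\in R$, so all three lower facets of $Y$ are in $R$. This is excluded. If $l\geq3$, let $j$ be the last index with $c_j<q$, and put $i=\max(j,2)$. Then $c_{i-1}<q$ and $c_{i+1}>r$, which gives a wider wedge.
\end{proof}

\begin{lemma}\label{lem-first}
In a flip-free frame, let $X\in\cL$ be the first upper facet of some $S\in R$. Then some maximal element of $R$ has a first upper facet $\widetilde X$ with $X\preceq\widetilde X$ in $\cL$.
\end{lemma}
\begin{proof}
We use downward induction on $X$ in $\cL$. Apply Lemma \ref{lem-climb} to $S$. Since $A$ is a face of $\cL$, (F1) excludes case (2). So $X_1=A\cup c_l\in\cL$. If $l=1$, then $S$ is itself maximal.

Let $l\geq2$. If $c_{l-1}>r$, then the first index $i$ with $c_i>r$ gives a wedge, against Lemma \ref{lem-wedge}. So $c_{l-1}<q$, and $X_1$ is the first upper facet of $A\cup\{c_{l-1},c_l\}\in R$. The triangle $A$ is an upper facet of $X$ and a lower facet of $X_1$. Thus $X\prec X_1$, and the induction hypothesis applies to $X_1$.
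\end{proof}

We now bring in $\cW'$. Call a tetrahedron $X$ with $X^+=(u,w)$ \emph{low} if $\cW'$ has no edge $(x,y)$ with $x<u<y<w$. If $X$ is not low, then
\begin{equation}\label{eq-triangle}
\cW'\text{ has a triangle }(x,y,z)\text{ with }x<u<y<w\leq z.
\end{equation}
Indeed, choose such an edge with $y-x$ maximal. It is not $(1,n)$, so it lies in a triangle whose third vertex $z$ is outside $[x,y]$. Maximality rules out both $z<x$ and $y<z<w$.

\begin{lemma}\label{lem-low}
\leavevmode
\begin{enumerate}
\item If $S\in R$ and $S^+\in\cW$, then the second upper facet of $S$ is low.
\item If $X\dashrightarrow X_1$ in $\cL$, where $X_1$ is low and $X$ is not, then $X\notin\cL'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $S=(p,a,q,b,r)$. If $(p,a,q,r)$ is not low, then \eqref{eq-triangle} gives a triangle $(x,y,z)$ of $\cW'$ with $x<a<y<r\leq z$. As $(q,r)$ is an edge of $\cW$ and $\cW\leq_2\cW'$, Lemma \ref{lem-second} gives $y\leq q$. Then $x<a<y<b<z$, contradicting (F2).

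(2) Let $A=X\cap X_1=(p,q,r)$. As $A$ is an upper facet of $X$, we have $X^+=(u,r)$ with $u\in\{p,q\}$. As it is a lower facet of $X_1=A\cup s$, either $p<s<q$ and $X_1^+=(s,r)$, or $s>r$ and $X_1^+=(q,s)$. Take a triangle $(x,y,z)$ of $\cW'$ with $x<u<y<r\leq z$.

Suppose that $u=p$. Applying (F2) to the edges $(p,q)$ and $(p,r)$ gives $y\geq q$ and $z=r$. Then $X_1$ is not low, as witnessed by the edge $(x,y)$ if $s<q$ and by the edge $(x,r)$ if $s>r$. This is a contradiction.

Hence $u=q$, so $x<q<y<r$. Since $X_1$ is low, we must have $p<s<q$ and $x\geq s$. Thus $p<x<q<y<r$, and the edge $(x,y)$ of $\cL'$ crosses $A$. So $A$ is not a face of $\cL'$.
\end{proof}

\begin{proposition}\label{prop-noobs}
A flip-free frame has no obstruction.
\end{proposition}
\begin{proof}
Suppose otherwise. Among the counterexamples on $[n]$, choose one with $\#R$ minimal and, subject to this, with $\#J$ maximal. Let $S\preceq S'$ be an obstruction.

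\emph{Step 1. Every maximal element $S_0$ of $R$ has its first upper facet in $J$ and its second upper facet outside $J$.}

The first upper facet precedes the second and $J$ is an ideal. So if the claim fails, either both facets are in $J$ or neither is. In either case $S_0^+\notin\cW$. Hence $\cW$ is also a section of the triangulation $\cL_1$ obtained from $\cL$ by the decreasing flip at $S_0$. Replacing $\cL$ by $\cL_1$ gives a flip-free frame with region $R\setminus\{S_0\}$. Let $J_1$ be the ideal of $\cL_1$ below $\cW$.

If $S'\neq S_0$, then $S\preceq S'$ is an obstruction in the new frame. If $S'=S_0$, then both upper facets of $S_0$ are in $J$, so its lower facets are in $J_1$. These tetrahedra lie below $\cW$, hence below $\cW'$, so none is in $\cL'\setminus J'$. Thus $S\neq S_0$, and $S\preceq S''\dashrightarrow S_0$ for some $S''\in R$. Then $S\preceq S''$ is an obstruction in the new frame. Both cases contradict the minimality of $\#R$.

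\emph{Step 2. If $X\in\cL\setminus J$ and $X\notin\cL'$, then there is a low $X^*\in\cL\setminus J$ with $X^*\preceq X$.}

By (F3), $X$ is an upper facet of some $S_1\in R$. It is not the first one, since otherwise Lemma \ref{lem-first} and Step 1 would put $X$ in $J$. So $S_1^+$ is a lower facet of $X$. If $S_1^+\in\cW$, then $X$ is low by Lemma \ref{lem-low}(1). If not, then $S_1^+$ is an upper facet of some $X_0\in\cL\setminus J$. We have $X_0\notin\cL'$ by (F1), and $X_0\prec X$. The claim follows by induction.

\emph{Step 3.} The second upper facet of a maximal element of $R$ is outside $J$ by Step 1, and outside $\cL'$ by (F1). By Step 2, $\cL\setminus J$ contains low tetrahedra. Let $X_1$ be minimal among them.

Suppose that $X_1$ is minimal in $\cL\setminus J$. Adding it to $J$ replaces $\cW$ by an increasing flip $\cW_1$, whose only new edge is $X_1^+$. Since $X_1$ is low, $\cW_1\leq_2\cW'$ by Lemma \ref{lem-second}. The resulting frame still has an obstruction, contradicting the maximality of $\#J$.

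Hence $X\dashrightarrow X_1$ for some $X\in\cL\setminus J$, and $X$ is not low. By Lemma \ref{lem-low}(2), $X\notin\cL'$. Step 2 now gives a low $X^*\in\cL\setminus J$ with $X^*\preceq X\prec X_1$, contradicting the choice of $X_1$.
\end{proof}

\subsection{Equality of the orders}

\begin{theorem}\label{thm-four}
We have $\cS_1(m,4)=\cS_2(m,4)$ for all $m$.
\end{theorem}
\begin{proof}
This is clear for $m\leq6$. Let $m\geq7$, put $v=m-1$, and suppose that $\cT\leq_2\cT'$. Write $\cT=\cQ[\cW]$ and $\cT'=\cQ'[\cW']$ as in Lemma \ref{lem-expand}, with $\cL=\lk_v\cQ$ and $\cL'=\lk_v\cQ'$. By Lemma \ref{lem-ops},
\[\cQ\leq_2\cQ',\qquad\cL'\leq_2\cL,\qquad\cW\leq_2\cW'.\]
By induction and \eqref{eq-common}, some $\cP\in\cS(v,5)$ has both $\cQ$ and $\cQ'$ as sections. Choose such a $\cP$ which is minimal for $\leq_1$. Then $\cM=\lk_v\cP$ has $\cL$ and $\cL'$ as sections, so we have a frame.

This frame is flip-free. For suppose that all lower facets of a $6$-tuple $Y$ are in $R$. Their cones with $v$ are the upper facets of $Y\cup v$. So $\cP$ has a decreasing flip at $Y\cup v$, which removes just the faces containing $Y^-\cup v$. Now $Y^-=(y_0,y_2,y_4)$ contains $(Y\setminus y_1)^-$ and equals $(Y\setminus y_5)^+$. By (F1), it is a face of neither $\cL$ nor $\cL'$. Thus $\cQ$ and $\cQ'$ survive the flip, contradicting the minimality of $\cP$.

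Let $K$ be the ideal of $\cM$ generated by the simplices with an upper facet in $J\cup J'$, and let $\cV$ be the corresponding section. Every tetrahedron of $J\cup J'$ is weakly below $\cV$. We claim that every $F\in(\cL\setminus J)\cup(\cL'\setminus J')$ is weakly above $\cV$.

If not, then $F$ is a lower facet of some $S\in K$, and $S\preceq S'$ where $S'$ has an upper facet $F'\in J\cup J'$. Since $\cL'\leq_2\cL$, the simplex $S$ is not below $\cL'$ and the simplex $S'$ is below $\cL$. So both are in $R$. It follows that $F\notin\cL$ and $F'\notin\cL'$. Hence $S\preceq S'$ is an obstruction, contradicting Proposition \ref{prop-noobs}. This proves the claim.

A triangle of $\cW$ is either on the boundary of $C(m-2,3)$ or shared by a member of $J$ and a member of $\cL\setminus J$. In both cases it is a face of $\cV$. Now compare $\cT=\cQ[\cW]$ with
\[\cP[\cV]=\{S\in\cP\mid v\notin S\}\ \cup\ (\cM\setminus K)*v\ \cup\ K*m\ \cup\ \cV*v*m.\]
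The simplices of $\cQ$ which avoid $v$ are faces of $\cP[\cV]$, as are all faces of $\cP$ which avoid $v$. The members of $(\cL\setminus J)*v$, $J*m$ and $\cW*v*m$ are faces of $\cP[\cV]$ by what we have just shown. So $\cT$ is a section of $\cP[\cV]$, and in the same way so is $\cT'$. By \eqref{eq-common}, $\cT\leq_1\cT'$.
\end{proof}

\begin{remark}
The hypothesis in Proposition \ref{prop-noobs} is needed, and this is the source of the counterexample. The simplices $\mathtt{13678}$, $\mathtt{12378}$, $\mathtt{12367}$, $\mathtt{12346}$, $\mathtt{12456}$, $\mathtt{23456}$ form the region of a frame with an obstruction. In dimension four one escapes by the flip at $\mathtt{123678}$. A cone from a new last vertex admits no increasing flip, and coning these simplices with $9$ gives group (ii) in Section \ref{sec-five}.
\end{remark}

\section{The higher Stasheff--Tamari orders with few vertices}\label{sec-few}

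Assume that $m\geq\delta+2$. A set $I$ of $(\delta+2)$-tuples in $[m]$ is \emph{consistent} if, for every $(\delta+3)$-tuple $P$, the set $\{i\mid P\setminus p_i\in I\}$ is an initial or final segment of $\{0,\dots,\delta+2\}$. The higher Bruhat order $\cB(m,\delta+1)$ consists of the consistent sets, with the order generated by adding one tuple at a time.

\begin{theorem}[{Ziegler \cite[Theorems 4.1, 4.4 and 4.5]{Zie}}]\label{thm-ziegler}
The poset $\cB(m,k)$ has minimum $\varnothing$. It is ordered by inclusion if $m-k\leq4$, and it is a lattice if $m-k\leq3$.
\end{theorem}

\subsection{Comparison with the higher Bruhat orders}

For consistent $I$, let $g(I)$ be the set of $(\delta+1)$-tuples $F$ such that, for every $x\notin F$,
\begin{equation}\label{eq-g}
F\cup x\in I\iff F\text{ is an upper facet of }F\cup x.
\end{equation}
This map is studied in \cite{Tho,W23}, and its surjectivity goes back to \cite{RS}. We include a proof of the following known fact in order to fix conventions.

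\begin{lemma}\label{lem-g}
The map $g$ is an order-preserving map $\cB(m,\delta+1)\to\cS_1(m,\delta)$.
\end{lemma}
\begin{proof}
By Gale's criterion, $g(\varnothing)$ is the lower triangulation. Let $I$ and $I'=I\cup\{Z\}$ be consistent, with $Z\notin I$. Then $g(I)$ and $g(I')$ can differ only in facets $Z\setminus z$ of $Z$.

Fix $x\notin Z$ and let $P=Z\cup x$. As both sets are consistent, the truth value of ``$P\setminus z\in I$'' is constant for $z<x$, constant for $z>x$, and opposite on the two sides. The same holds for ``$Z\setminus z$ is an upper facet of $P\setminus z$''. So condition \eqref{eq-g} at $x$ holds for all facets of $Z$ or for none. The remaining condition, at $x=z$, selects the lower facets for $I$ and the upper facets for $I'$. Hence $g(I')$ is either $g(I)$ or its increasing flip at $Z$. The lemma follows by induction from $\varnothing$.
\end{proof}

We need a right inverse of $g$ which respects the second order. It is a variant of Thomas's map $\cS(m,\delta)\to\cB(m-1,\delta)$ \cite{Tho}. For a tuple $Z$, let $\pi_Z\colon[m]\to Z$ send $x$ to the least element of $Z$ which is at least $x$, or to $\max Z$ if there is none. Put
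\[\lambda(\cT)=\{Z\mid\#Z=\delta+2,\ \pi_Z\cT\text{ is the upper triangulation of }C(Z,\delta)\}.\]

\begin{lemma}\label{lem-lambda}
The set $\lambda(\cT)$ is consistent, and $g(\lambda(\cT))=\cT$. If $\cT\leq_2\cT'$, then $\lambda(\cT)\subseteq\lambda(\cT')$.
\end{lemma}
\begin{proof}
Let $P$ be a $(\delta+3)$-tuple. For $0\leq i\leq\delta+1$, let $\varepsilon_i$ be the contraction of $P$ which identifies $p_i$ and $p_{i+1}$. Up to relabelling, $\pi_{P\setminus p_i}=\varepsilon_i\pi_P$ for these $i$, and $\pi_{P\setminus p_{\delta+2}}=\varepsilon_{\delta+1}\pi_P$. So it suffices to show that the $i$ for which $\varepsilon_i\pi_P\cT$ is upper form an initial or final segment.

Place $\pi_P\cT$ on a maximal chain of triangulations of $C(P,\delta)$. By Theorem \ref{thm-rambau}, the flips of this chain form one of the two triangulations of $C(P,\delta+1)$, taken in an order compatible with $\preceq$. Thus they are the lower facets $P\setminus p_j$ in decreasing order of $j$, or the upper facets in increasing order of $j$. The flip at $P\setminus p_j$ changes the contraction by $\varepsilon_i$ from lower to upper exactly when $i\in\{j-1,j\}$. This yields a final segment in the first case and an initial segment in the second.

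If $F\in\cT$ and $x\notin F$, then $F\in\pi_{F\cup x}\cT$, so \eqref{eq-g} holds with $I=\lambda(\cT)$. Hence $\cT\subseteq g(\lambda(\cT))$, and equality holds since both are triangulations. The last statement follows from Lemma \ref{lem-ops}.
\end{proof}

\begin{theorem}\label{thm-few}
If $m\leq\delta+5$, then $\cS_1(m,\delta)=\cS_2(m,\delta)$.
\end{theorem}
\begin{proof}
Let $\cT\leq_2\cT'$. Then $\lambda(\cT)\subseteq\lambda(\cT')$, so $\lambda(\cT)\leq\lambda(\cT')$ in $\cB(m,\delta+1)$ by Theorem \ref{thm-ziegler}. Applying $g$ gives $\cT\leq_1\cT'$.
\end{proof}

Theorem \ref{thmB} now follows from Corollary \ref{cor-fail}, Theorem \ref{thm-four}, Theorem \ref{thm-few}, and the case $\delta\leq3$ from \cite{ER}.

\subsection{The lattice property}

A poset $E$ is a \emph{retract} of a poset $E'$ if there are order-preserving maps $i\colon E\to E'$ and $f\colon E'\to E$ with $fi=\mathrm{id}$. A retract of a lattice is a lattice, with join $f(ix\vee iy)$ and meet $f(ix\wedge iy)$.

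\begin{theorem}\label{thm-lattice}
For $k=1,2$, the poset $\cS_k(m,\delta)$ is a lattice if and only if $\delta\leq3$ or $m\leq\delta+4$.
\end{theorem}
\begin{proof}
The case $\delta\leq3$ is in \cite{ER}. If $m\leq\delta+4$, then the two orders agree, and $\lambda$ and $g$ exhibit them as a retract of the lattice $\cB(m,\delta+1)$.

For the converse we use the computation from \cite{ERR} that $\cS_2(9,4)$ is not a lattice. By Proposition \ref{prop-up}(2) and Lemma \ref{lem-ops}, $\cS_2(m,\delta)$ is a retract of the dual of $\cS_2(m+1,\delta+1)$. Hence $\cS_2(\delta+5,\delta)$ is not a lattice for any $\delta\geq4$, and it equals $\cS_1(\delta+5,\delta)$ by Theorem \ref{thm-few}. Finally, $\cS_k(m,\delta)$ is a retract of $\cS_k(m+1,\delta)$ by Proposition \ref{prop-up}(1).
\end{proof}

\section{Higher Auslander algebras of type $A$}\label{sec-alg}

Let $A_n^d$ be the higher Auslander algebra of type $A$, with $d$-cluster-tilting module $M^{(d,n)}$, in the notation of \cite{W20}. The basic tilting modules in $\operatorname{add}M^{(d,n)}$ correspond to triangulations of $C(n+2d,2d)$ \cite{OT}. By \cite[Theorem D]{W20}, the first order is generated by left mutation, and the second is inclusion of the categories ${}^\perp T$.

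Similarly, the equivalence classes of $d$-maximal green sequences of $A_n^d$ correspond to triangulations of $C(n+2d+1,2d+1)$. By \cite[Theorem E]{W20}, the first order is generated by increasing elementary polygonal deformations, and the second is reverse inclusion of sets of summands. In both settings $m-\delta=n$, so Theorems \ref{thmB} and \ref{thmC} give the following.

\begin{corollary}\label{cor-alg}
\leavevmode
\begin{enumerate}
\item The two orders on tilting modules in $\operatorname{add}M^{(d,n)}$ agree if and only if $d\leq2$ or $n\leq5$.
\item The two orders on equivalence classes of $d$-maximal green sequences of $A_n^d$ agree if and only if $d=1$ or $n\leq5$.
\item Each of these four orders is a lattice if and only if $d=1$ or $n\leq4$.
\end{enumerate}
\end{corollary}

Happel and Unger \cite{HU} proved that the two classical orders on tilting modules have the same Hasse diagram. The higher-dimensional version of their theorem raised in \cite{W20} is therefore false for $A_6^3$.

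\end{document}
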